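\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\X{{\mathcal X}}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\def\ee{{\mathrm e}}
\def\ul{{\mathrm{ul}}}
\def\loc{{\mathrm{loc}}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title[Benjamin--Ono without decay or periodicity]{An explicit formula for the Benjamin--Ono equation without decay or periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s>-1/2$, we construct the Benjamin--Ono flow, globally in time and by an explicit formula, on the space of all data whose linear evolution stays in the uniformly local Sobolev space $H^s_\ul$. This condition is necessary. The result applies to every bounded H\"older function, and it gives global wellposedness for quasiperiodic data in $H^m(\T^d)$, $m>d/2+1$. It fails for some bounded continuous data.
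\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Benjamin--Ono equation}
We study real valued solutions on the line of the internal wave model of Benjamin \cite{B} and Ono \cite{O},
\begin{equation}\label{BO}
\partial_tu=\partial_x(|D|u-u^2)\ ,\qquad D:=-i\partial_x\ .
\end{equation}
Let $H^\infty_r$ be the space of real functions belonging to every $H^j(\R)$. Each $u_0\in H^\infty_r$ generates a unique solution in $C(\R,H^\infty_r)$ \cite{Saut,ABFS}, which we call a \emph{regular solution}. For $s>-1/2$, the flow extends continuously to $H^s(\T)$ by G\'erard--Kappeler--Topalov \cite{GKT}, and to $H^s(\R)$ by Killip--Laurens--Vi\c{s}an \cite{KLV}. It does not extend to $H^{-1/2}(\T)$ \cite{GKT}.

Less is known about other behaviours at infinity. Bores and Zhidkov spaces are treated in \cite{ILS,Ga}, and J\"ockel \cite{J} has a local theory near a class of bounded backgrounds. For quasiperiodic data, Aitzhan and Ambrose \cite{AA} proved local wellposedness and pointed out that the conservation laws do not control the relevant norms. See \cite{P,Sc,W} for later work. We know of no earlier global result for general quasiperiodic data, or for general smooth bounded data. We shall obtain both from an explicit formula.

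\subsection{The Lax pair}
Let $\Pi$ be the Fourier projector on $\xi\geq0$, and set $L^2_+:=\Pi L^2$, $H^r_+:=\Pi H^r$, $\la f\vert g\ra:=\int f\overline g$. The Lax pair of \eqref{BO} is
$$L_u:=D-T_u\ ,\qquad B_u:=i(T_{|D|u}-T_u^2)\ ,\qquad T_uf:=\Pi(uf)\ .$$
Let $G$ be the adjoint of multiplication by $x$ on $L^2_+$, and $I_+(f):=\hat f(0^+)$. G\'erard \cite{G} proved that, for $u_0\in H^2(\R)$ and $z$ in the upper half plane $\C_+$,
\begin{equation}\label{Ger}
\Pi u(t,z)=\frac1{2i\pi}I_+\big[(G-2tL_{u_0}-z)^{-1}\Pi u_0\big]\ ,
\end{equation}
together with a separate formula on the torus. Chen \cite{C} extended \eqref{Ger} to $L^2(\R)$. Pan and Tian \cite{PT} state it in $H^s(\R)$, $s>-1/2$, as a limit along smooth approximations. The survey \cite{GGM} describes many applications and related formulae. All these versions of \eqref{Ger} use decay, since $\Pi u_0$ is in general not defined for a bounded function $u_0$.

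\subsection{The phase space}
Fix a real function $\chi\in C^\infty_c(\R)$ equal to $1$ near $0$. The space $H^s_\ul$ is defined by the norm $\sup_{x_0}\|\chi(\cdot-x_0)u\|_{H^s}$. An element $u$ of this space can be paired with any smooth function which is $O(x^{-2})$ with all its derivatives. This defines by duality $\partial_x|D|u$ and the linear evolution $S(t)u:=\ee^{t\partial_x|D|}u$. It also defines the Poisson extension
$$u(z):=\frac{\Im z}{\pi}\int_\R\frac{u(x)}{|x-z|^2}\,dx\ ,\qquad z\in\C_+\ ,$$
from which $u$ is recovered as a boundary value.

The linear flow does not preserve $H^s_\ul$, because waves coming from infinity may focus. We therefore set
\begin{gather*}
\|u_0\|_{s,T}:=\sup_{|t|\le T}\|S(t)u_0\|_{H^s_\ul}\ ,\\
\X^s:=\{u_0\in H^s_\ul\text{ real valued}\ :\ \|u_0\|_{s,T}<\infty\text{ for every }T\}\ .
\end{gather*}
This vector space contains the real elements of $H^s(\R)$, the real periodic $H^s$ functions of any period, and, by \eqref{incl} below, the real elements of $H^r_\ul$ for $r>s+1/2$. In particular, \emph{every real bounded H\"older function belongs to $\X^s$ for some $s>-1/2$}, and $\bigcap_s\X^s$ is the space $C^\infty_b$ of real functions which are bounded with all their derivatives.

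We say that $u_0^n\to u_0$ \emph{boundedly} in $\X^s$ if $u_0^n\to u_0$ in $\mathcal D'(\R)$ and $\sup_n\|u_0^n\|_{s,T}<\infty$ for every $T$. This implies convergence in $H^r_\loc$ for every $r<s$.

\subsection{The explicit formula}
For real $u_0\in H^s_\ul$ with $s>-1/2$, the operator $L_{u_0}$ is bounded and symmetric from $H^{1/2}_+$ to $H^{-1/2}_+$ (see Lemma \ref{prod}). Our main result is the following.

\begin{theorem}\label{main}
Let $s>-1/2$.
\begin{enumerate}
\item[(i)] The flow of \eqref{BO} on $H^\infty_r$ has a unique extension $\Phi_t:\X^s\to\X^s$, $t\in\R$, such that $\Phi_{t_n}u_0^n\to\Phi_tu_0$ boundedly whenever $t_n\to t$ and $u_0^n\to u_0$ boundedly. The maps $\Phi_t$ form a group.
\item[(ii)] Let $u_0\in\X^s$ and $u(t):=\Phi_tu_0$. For every $t\in\R$ and $z\in\C_+$, the linear equation
\begin{equation}\label{lin}
(x-2tL_{u_0}-\overline z)\,\psi=1\quad\text{in }\mathcal D'(\R)
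\end{equation}
has exactly one solution $\psi=\psi_{t,z}\in H^{1/2}_+$. It satisfies $\|\psi\|_{L^2}^2=\pi/\Im z$, and the Poisson extension of $u(t)$ is
\begin{equation}\label{formula}
u(t,z)=\frac1{2\Im z}-\frac{\la L_{u_0}\psi\vert\psi\ra}{\la\psi\vert\psi\ra}\ .
\end{equation}
\item[(iii)] Let $u_0^n\to u_0$ boundedly and in $H^s_\loc$. If $S(t)u_0^n\to S(t)u_0$ in $H^s_\loc$ for a given $t$, then $\Phi_tu_0^n\to\Phi_tu_0$ in $H^s_\loc$.
\item[(iv)] If $s\geq0$, then $u$ solves \eqref{BO} in the sense of distributions. If $s>3/2$, it is the only solution in $L^\infty_\loc(\R,W^{1,\infty}(\R))$ with datum $u_0$.
\end{enumerate}
\end{theorem}

In particular, every datum in $C^\infty_b$ has a unique global solution in $C^\infty_b$.

\begin{remark}
By density, and by (iv) in the periodic case, $\Phi_t$ coincides on $H^s(\R)$ and on $H^s(\T)$ with the flows of \cite{KLV,GKT}. Thus one formula covers both geometries in the whole range $s>-1/2$, and it also covers $H^s(\R)+H^s(\T)$. For regular solutions, \eqref{Ger} can be written $\Pi u(t,z)=\frac1{2i\pi}\la\Pi u_0\vert\psi\ra$. By Lemma \ref{stab}, this identity persists for $u_0\in H^s(\R)$. Without decay this pairing need not converge, since $\psi$ has a tail of size $1/x$, whereas \eqref{formula} is quadratic in $\psi$.
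\end{remark}

\subsection{Optimality}
Theorem \ref{main} rests on a two sided comparison between the nonlinear and the linear flows, at each fixed time.

\begin{theorem}\label{comp}
Let $s>-1/2$ and $M,T>0$. There is a constant $C$ with the following property. If $u$ is a regular solution with $\|u_0\|_{H^s_\ul}\le M$, if $|t|\le T$, and if one of the two norms
$$\|u(t)\|_{H^s_\ul}\ ,\qquad \|S(t)u_0\|_{H^s_\ul}$$
is at most $M$, then the other is at most $C$.
\end{theorem}

Hence $\X^s$ cannot be enlarged. If a sequence of regular solutions is bounded in $H^s_\ul$, locally uniformly in time, then any limit of their data belongs to $\X^s$. One might still hope for a flow on all bounded data, with values in a larger space of distributions. The next theorem rules this out, as far as limits of regular solutions are concerned.

\begin{theorem}\label{div}
Let $u_0\in L^2_\ul$ be real, with $S(t)u_0\notin H^{-1/2}_\loc$ for some $t$. Let $u^n$ be regular solutions whose data are bounded in $L^2_\ul$ and converge to $u_0$ in $\mathcal D'$. Then
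$$\forall z\in\C_+\ ,\quad u^n(t,z)\longrightarrow-\infty\ .$$
In particular $u^n(t)$ is unbounded in every $H^r_\ul$. This happens at $t=1$ for
$$u_0(x)=\frac{\cos(x^2/4)}{\sqrt{\log(2+x^2)}}\ .$$
\end{theorem}

So, for $r\geq0$, the formula applies to all data in $H^r_\ul$ if and only if $r>0$, and H\"older continuity cannot be weakened to uniform continuity. The example is of the type used for dispersive blow up by Bona and Saut \cite{BS}.

\subsection{Almost periodic data}
\begin{theorem}\label{ap}
\begin{enumerate}
\item[(i)] Let $u_0\in\X^s$, $s>1/2$, be almost periodic in the sense of Bohr. For every $t$, $\Phi_tu_0$ is almost periodic, and its frequencies lie in the group generated by those of $u_0$.
\item[(ii)] Let $\omega\in\R^d$ have rationally independent entries, let $m>d/2+1$, and let $F_0\in H^m(\T^d)$ be real. There is a unique real $F\in C(\R,H^m(\T^d))$ such that $F(0)=F_0$ and $F(t,\omega x)$ solves \eqref{BO}.
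\end{enumerate}
\end{theorem}

No smallness and no Diophantine condition are required.

\subsection{Organization of the paper}
Section \ref{s:reg} derives \eqref{formula} for regular solutions, using the unitary operators of \cite{G}. Section \ref{s:comp} proves Theorem \ref{comp}. As in \cite{GKT,KLV}, we measure Sobolev regularity by powers of the Lax operator. The main new step is an analysis of \eqref{lin} in phase space, which shows that $\psi_{t,z}$ is one derivative smoother than $S(t)u_0$. Theorem \ref{main} is proved in Section \ref{s:main}, Theorem \ref{div} in Section \ref{s:div}, and Theorem \ref{ap} in Section \ref{s:ap}. Section \ref{s:final} lists what remains open.

\section{Proof of the explicit formula for regular solutions}\label{s:reg}
Let $u$ be a regular solution. Define $U(t)$ by $U'=B_{u(t)}U$, $U(0)=\mathrm{Id}$, and set $W(t):=U(t)\ee^{itL_{u_0}^2}$. We use the following facts from \cite{G}: the operator $W(t)$ is unitary on $L^2_+$, it satisfies
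\begin{equation}\label{conj}
L_{u(t)}W(t)=W(t)L_{u_0}\ ,
\end{equation}
and, for all $f\in L^2_+$ and $z\in\C_+$,
\begin{equation}\label{Wf}
(W(t)f)(z)=\frac1{2i\pi}I_+\big[(G-2tL_{u_0}-z)^{-1}f\big]\ .
\end{equation}
Section 3 of \cite{G} carries out the computation for $f=\Pi u_0$. It is the same for any $f$, as recorded in the proof of \cite[Lemma 3.1]{C}. Since the domain of $L_u^j$ is $H^j_+$, both $W(t)$ and $W(t)^*$ preserve $H^\infty_+$. We write $\la x\ra:=(1+x^2)^{1/2}$ and
$$k_z(x):=\frac1{x-\overline z}\ ,\qquad\text{so that}\quad h(z)=\frac1{2i\pi}\la h\vert k_z\ra\quad\text{for }h\in L^2_+\ .$$

\begin{lemma}\label{reg}
The function $\psi:=W(t)^*k_z$ satisfies \eqref{lin}, \eqref{formula} and $\|\psi\|_{L^2}^2=\pi/\Im z$. Moreover $\la x\ra^\rho(\psi-k_z)\in H^\infty$ for every $\rho<3/2$.
\end{lemma}

\begin{proof}
Let $\varphi\in\mathcal S(\R)$. Then $G\Pi\varphi=\Pi(x\varphi)$ and $I_+(\Pi\varphi)=\int\varphi$. Applying \eqref{Wf} to $f=(G-2tL_{u_0}-z)\Pi\varphi$, we get
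$$\int\varphi\,dx=\la f\vert\psi\ra=\la\varphi\vert(x-2tL_{u_0}-\overline z)\psi\ra\ ,$$
which is \eqref{lin}. With $y=\Im z$, we have $\|k_z\|_{L^2}^2=\pi/y$ and $\la Dk_z\vert k_z\ra=\pi/(2y^2)$. Hence, by \eqref{conj},
$$\la L_{u_0}\psi\vert\psi\ra=\la L_{u(t)}k_z\vert k_z\ra=\frac\pi y\Big(\frac1{2y}-u(t,z)\Big)\ ,$$
which is \eqref{formula}. Finally, \eqref{lin} reads $\psi-k_z=2tk_zL_{u_0}\psi$, so $\la x\ra(\psi-k_z)\in H^\infty$. It follows that $\la x\ra D\psi$ and $\la x\ra u_0\psi$ are in $H^\infty$. Since $\Pi$ is bounded on $L^2(\la x\ra^{2\rho}dx)$ for $|\rho|<1/2$, we get $\la x\ra^\rho L_{u_0}\psi\in H^\infty$ for $\rho<1/2$, and the last claim follows.
\end{proof}

\section{Proof of the comparison theorem}\label{s:comp}
The proof relies on two lemmas.

\begin{lemma}\label{scale}
Let $s>-1/2$ and $u\in H^\infty_r$.
\begin{enumerate}
\item[(i)] If $\|u\|_{H^s_\ul}\le M$, then $L_u+\kappa\geq1$ for some $\kappa=\kappa(s,M)$. For any $\kappa$ such that $L_u+\kappa\geq1$, and $-1/2\le r\le1+s$,
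$$\|(L_u+\kappa)^rf\|_{L^2}\simeq\|f\|_{H^r}\ ,$$
with constants depending only on $r,s,M,\kappa$.
\item[(ii)] If $L_u+\kappa\geq1$, and $\|(L_u+\kappa)^{1+s}k_z\|_{L^2}\le E$ for all $z$ on a line $\Im z=y>0$, then $\|u\|_{H^s_\ul}\le C(s,\kappa,y,E)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{key}
Given $s>-1/2$ and $M,T>0$, there is $y\geq1$ such that, for $u_0\in H^\infty_r$ with $\|u_0\|_{H^s_\ul}\le M$ and for $|t|\le T$,
$$1+\sup_{\Im z=y}\|\psi_{t,z}\|_{H^{1+s}}\simeq1+\|S(t)u_0\|_{H^s_\ul}\ ,$$
with constants depending only on $s,M,T$.
\end{lemma}

We first deduce Theorem \ref{comp}. Choose $\kappa$ for $u_0$ as in Lemma \ref{scale}(i). By \eqref{conj}, $L_{u(t)}+\kappa\geq1$, and
$$\|(L_{u(t)}+\kappa)^{1+s}k_z\|_{L^2}=\|(L_{u_0}+\kappa)^{1+s}\psi_{t,z}\|_{L^2}\simeq\|\psi_{t,z}\|_{H^{1+s}}\ .$$
If $\|S(t)u_0\|_{H^s_\ul}\le M$, Lemma \ref{key} bounds the right hand side on the line $\Im z=y$, and Lemma \ref{scale}(ii) bounds $u(t)$. If $\|u(t)\|_{H^s_\ul}\le M$, Lemma \ref{scale}(i) bounds the left hand side, and Lemma \ref{key} bounds $S(t)u_0$. \qed

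\medskip
Note also that, when $u_0$ and $u(t)$ both have norm at most $M$ in $H^s_\ul$, \eqref{conj} and Lemma \ref{scale}(i) give
\begin{equation}\label{Wb}
\|W(t)f\|_{H^r}\simeq\|f\|_{H^r}\ ,\qquad-1/2\le r\le1+s\ .
\end{equation}
The rest of this section proves the two lemmas.

\subsection{Weighted norms in phase space}
Let $0<|t|\le T$. Implicit constants are independent of $t$. We set
\begin{gather*}
\tau:=|t|\ ,\quad s_+:=\max(s,0)\ ,\quad\theta:=\max(-s,0)<\tfrac12\ ,\quad\sigma:=1-\theta\ ,\\
Q:=x-2tD=\ee^{-itD^2}x\,\ee^{itD^2}\ ,\qquad\lambda:=x-2t\xi\ .
\end{gather*}
Thus $s=s_+-\theta$ and $1+s=s_++\sigma$. We shall often use
\begin{equation}\label{max}
\tau\la\xi\ra\lesssim\max(\la x\ra,\la\lambda\ra)\ .
\end{equation}

Let $Vf(x,\xi)$ be the Fourier transform of $\chi(\cdot-x)f$ at $\xi$. For a product $m$ of powers of $\la x\ra$, $\la\xi\ra$, $\la\lambda\ra$, set $\|f\|_{[m]}:=\|mVf\|_{L^2(\R^2)}$. These are modulation space norms. The weights satisfy $m(Z+Z')\lesssim m(Z)\la Z'\ra^n$ for some $n$, uniformly in $t$. We use two standard properties, which follow from the independence of the norms from the window $\chi$ and from the almost diagonalization of pseudodifferential operators by wave packets \cite[Chapters 11 and 14]{Gr}.
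\begin{enumerate}
\item[(a)] We have $\|f\|_{[\la x\ra^p\la\xi\ra^r]}\simeq\|\la x\ra^pf\|_{H^r}$. Since $\ee^{itD^2}$ moves a wave packet from $(x,\xi)$ to $(\lambda,\xi)$, also $\|f\|_{[\la\lambda\ra^p\la\xi\ra^r]}\simeq\|\la x\ra^p\ee^{itD^2}f\|_{H^r}$.
\item[(b)] If $|c^{(j)}|\le C_j\la\cdot\ra^r$ for all $j$, then $\|c(Q)f\|_{[m]}\lesssim\|f\|_{[m\la\lambda\ra^r]}$, with a constant proportional to the largest of finitely many $C_j$. The same holds for $c(x)$ with $\la x\ra^r$, and for $c(D)$ with $\la\xi\ra^r$.
\end{enumerate}
For $p<-1/2$ we have $\|\chi f\|_{H^s}\lesssim\|\la x\ra^pf\|_{H^s}\lesssim\|f\|_{H^s_\ul}$, so the $H^s_\ul$ norm is equivalent to the supremum of the middle norm over all translates of $f$. For instance, $\la x\ra\lesssim\la\lambda\ra\la\xi\ra$ gives $\la\lambda\ra^{s-r}\la\xi\ra^s\lesssim\la x\ra^{s-r}\la\xi\ra^r$ for $r>s$, whence
\begin{equation}\label{incl}
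\|\ee^{itD^2}f\|_{H^s_\ul}\lesssim\|f\|_{H^r_\ul}\ ,\qquad r>s+1/2\ .
\end{equation}

Let $\pi_+$ be a Fourier multiplier with a real smooth symbol, equal to $0$ for $\xi\le1/2$ and to $1$ for $\xi\geq1$. Let $\pi_-$ have the reflected symbol, and $\pi_0:=1-\pi_+-\pi_-$. These operators are bounded on $H^s_\ul$. For real $\phi$,
\begin{equation}\label{split}
\pi_+S(t)\phi=\ee^{itD^2}\pi_+\phi\ ,\qquad S(t)\phi=2\Re(\ee^{itD^2}\pi_+\phi)+S(t)\pi_0\phi\ .
\end{equation}
The operator $S(t)\pi_0$ is the convolution with a smooth function which is $O(x^{-2})$ with all its derivatives, so it maps $H^s_\ul$ to $C^\infty_b$. Hence $S(t)\phi$ and $\ee^{itD^2}\pi_+\phi$ have comparable norms in $H^s_\ul$, up to $O(\|\phi\|_{H^s_\ul})$.

We abbreviate
$$|f|_{p,q}:=\|f\|_{[\la\xi\ra^{s_+}\la x\ra^p\la\lambda\ra^q]}\ .$$

\begin{lemma}\label{prod}
\begin{enumerate}
\item[(i)] If $|p+q|<1/2$, then $\Pi$ is bounded for the weight $\la\xi\ra^r\la x\ra^p\la\lambda\ra^q$.
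\item[(ii)] If $q\geq\theta$, $q'\le-\theta$ and $q-q'>1/2+\theta$, then
\begin{align*}
|\phi f|_{p,q'}&\lesssim\tau^{-1/2-\theta}\|\phi\|_{H^s_\ul}|f|_{p,q}\ ,\\
\|\phi f\|_{H^{s_++q'}}&\lesssim\|\phi\|_{H^s_\ul}\|f\|_{H^{s_++q}}\ .
\end{align*}
For fixed $f$, the left hand sides tend to $0$ if $\phi\to0$ in $H^s_\loc$ while staying bounded in $H^s_\ul$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\Pi=\pi_++\tilde\pi(D)\Pi\pi_0$ with $\tilde\pi\in C^\infty_c$. The weight is comparable to $\la x\ra^{p+q}$ up to powers of $\la\xi\ra$, and $\pi_0$ and $\tilde\pi(D)$ absorb these powers by (b). The claim reduces to the boundedness of $\Pi$ on $L^2(\la x\ra^{2(p+q)}dx)$.

(ii) Fix $x$. Let $\phi_x:=\tilde\chi(\cdot-x)\phi$, where $\tilde\chi\in C^\infty_c$ equals $1$ on the support of $\chi$. Then $2\pi V(\phi f)(x,\cdot)=\hat\phi_x*Vf(x,\cdot)$. Set $\lambda':=x-2t\xi'$ and $\gamma:=q-q'-\theta>1/2$. From $\tau\la\xi-\xi'\ra\lesssim\max(\la\lambda\ra,\la\lambda'\ra)$ and Peetre's inequality, we get
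$$\frac{\la\xi\ra^{s_+}\la\lambda\ra^{q'}}{\la\xi'\ra^{s_+}\la\lambda'\ra^{q}}\lesssim\tau^{-\theta}\la\xi-\xi'\ra^s\big(\la\lambda\ra^{-\gamma}+\la\lambda'\ra^{-\gamma}\big)\ .$$
The norm of $\la\lambda\ra^{-\gamma}$ in $L^2(d\xi)$ is $C\tau^{-1/2}$. So the weighted convolution operator has Hilbert--Schmidt norm $\lesssim\tau^{-1/2-\theta}\|\phi_x\|_{H^s}$. Integration in $x$ gives the first estimate, and dominated convergence gives the last assertion. For the second estimate, repeat the argument with $\xi$ in place of $\lambda$ and $\tau=1$.
\end{proof}

\subsection{Proof of Lemma \ref{scale}}
(i) Apply Lemma \ref{prod}(ii) with $\min(s,0)$ in place of $s$ and $q'=-q$. For some $q<1/2$,
\begin{equation}\label{form}
|\la T_uf\vert f\ra|\lesssim\|u\|_{H^s_\ul}\|f\|_{H^q}^2\ .
\end{equation}
Hence, for large $\kappa$, $L_u+\kappa\geq1$ and $L_u+\kappa\simeq D+1$ as quadratic forms. The L\"owner--Heinz inequality gives the claim for $|r|\le1/2$, and the spectral theorem allows us to change $\kappa$.

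Let $1/2<r\le1+s$. Lemma \ref{prod}(ii), with $r-1$ in place of $s$, shows that $\|T_uf\|_{H^{r-1}}\lesssim\|f\|_{H^{r'}}$ for some $r'<r$. By interpolation,
$$\|(L_u+\kappa)f\|_{H^{r-1}}+\|f\|_{L^2}\simeq\|f\|_{H^r}\ .$$
So the claim for $r-1$ implies the claim for $r$, and we conclude by induction.

(ii) For $\phi\in H^\infty_r$ we have $\Pi(\phi k_z)=k_z\big(\Pi\phi+\overline{\Pi\phi(z)}\big)$. Therefore
\begin{equation}\label{rec}
\phi=2\Re\big[(x-\overline z)\Pi(\phi k_z)\big]-\frac y\pi\la\Pi(\phi k_z)\vert k_z\ra\ ,
\end{equation}
and
\begin{equation}\label{rec2}
\|\phi\|_{H^s_\ul}\le C_y\sup_{\Im z=y}\|\Pi(\phi k_z)\|_{H^s}\ .
\end{equation}
In particular $\|u\|_{H^s_\ul}\lesssim1+\sup_{\Im z=y}\|(L_u+\kappa)k_z\|_{H^s}$.

Let $s\le0$. By \eqref{form}, $1\le L_u+\kappa\le C(1+\|u\|_{H^s_\ul})(D+1)$. Since $2\theta<1$, the L\"owner--Heinz inequality gives
$$\|g\|_{H^s}\lesssim(1+\|u\|_{H^s_\ul})^\theta\,\|(L_u+\kappa)^sg\|_{L^2}\ .$$
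Thus $\|u\|_{H^s_\ul}\lesssim1+(1+\|u\|_{H^s_\ul})^\theta E$, which bounds $\|u\|_{H^s_\ul}$.

Let $s>0$. The hypothesis also holds with $s':=\max(s-1,0)$, so by induction $\|u\|_{H^{s'}_\ul}$ is bounded. Part (i), with $r=s\le1+s'$, then gives $\|(L_u+\kappa)k_z\|_{H^s}\lesssim E$. \qed

\subsection{Proof of Lemma \ref{key}}
The case $t=0$ is trivial. Take $z=iy$ and write $k:=k_{iy}$. By Lemma \ref{reg}, the function $f:=\psi_{t,iy}-k$ solves
\begin{equation}\label{feq}
(Q+iy)f+2t\,\Pi(u_0f)=2t\,Dk-2t\,\Pi(ku_0)\ .
\end{equation}
Fix $\delta$ with $0<2\delta<1/2-\theta$, and set
\begin{gather*}
a:=\tfrac12-2\delta>\theta\ ,\qquad b:=-\tfrac12-\delta\ ,\\
\|g\|_Y:=|g|_{\sigma,a}+|g|_{0,\sigma}\ ,\qquad\|h\|_Z:=|h|_{\sigma,b}+|h|_{0,-\theta}\ .
\end{gather*}
Lemma \ref{reg} shows that $\|f\|_Y<\infty$, because $\sigma+a<3/2$. By \eqref{max},
\begin{equation}\label{YH}
\tau^\sigma\|g\|_{H^{1+s}}\lesssim\|g\|_Y\ .
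\end{equation}
Since $|\sigma+b|<1/2$ and $\sigma-\delta>1/2$, Lemma \ref{prod} yields
\begin{equation}\label{pert}
\begin{aligned}
\tau|\Pi(\phi g)|_{\sigma,b}&\lesssim\|\phi\|_{H^s_\ul}|g|_{\sigma,\theta}\ ,\\
\tau|\Pi(\phi g)|_{0,-\theta}&\lesssim\|\phi\|_{H^s_\ul}|g|_{0,\sigma-\delta}\ .
\end{aligned}
\end{equation}

\emph{Step 1: inverting the left hand side of \eqref{feq}.} For $y\geq1$, the $j$-th derivative of $(\lambda+iy)^{-1}$ is bounded by $j!\,y^{-\delta}\la\lambda\ra^{\delta-1}$. By (b), with constants independent of $y$,
\begin{gather*}
|g|_{\sigma,a}\lesssim y^{-\delta}|(Q+iy)g|_{\sigma,b}\ ,\\
y^\delta|g|_{0,\sigma-\delta}+|g|_{0,\sigma}\lesssim|(Q+iy)g|_{0,-\theta}\ .
\end{gather*}
We now fix $y=y(s,M,T)$ so large that the terms \eqref{pert} with $\phi=u_0$ can be absorbed. Then, whenever $\|g\|_Y<\infty$ and $h=(Q+iy)g+2t\,\Pi(u_0g)$,
\begin{equation}\label{inv}
|g|_{\sigma,a}\lesssim|h|_{\sigma,b}\ ,\qquad|g|_{0,\sigma}\lesssim|h|_{0,-\theta}\ .
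\end{equation}
From now on, constants may depend on $y$.

\emph{Step 2: the source term.} For $\phi\in H^s_\ul$, set
$$N(\phi):=\|\la x\ra^b\phi\|_{H^s}\ ,\qquad N'(\phi):=\|\la x\ra^b\ee^{itD^2}\pi_+\phi\|_{H^s}\ .$$
The function $\pi_-\phi$ is holomorphic in the lower half plane, and
\begin{equation}\label{dec}
\Pi(k\phi)=k\,\pi_+\phi+R_\phi\ ,\qquad R_\phi:=\Pi(k\,\pi_0\phi)+(\pi_-\phi)(-iy)\,k\ .
\end{equation}
Here $(\pi_-\phi)(-iy)$ is the pairing of $\phi$ with a Schwartz function. By Lemma \ref{prod}(i), $\|\la x\ra^{1/2-\delta}R_\phi\|_{H^n}\lesssim N(\phi)$ for every $n$. Consequently
\begin{equation}\label{rem}
|R_\phi|_{p,q}\lesssim N(\phi)\qquad\text{if }p+q\le\tfrac12-\delta\ .
\end{equation}
Moreover $|k\,\pi_+\phi|_{p,q}\simeq|\pi_+\phi|_{p-1,q}$ by (b). We use three inequalities between weights:
\begin{align*}
\la x\ra^{-\theta}\la\lambda\ra^b&\lesssim(\tau\la\xi\ra)^{-\theta}\big(\la x\ra^b+\la\lambda\ra^b\big)\ ,\\
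\la x\ra^{-1}\la\lambda\ra^{-\theta}&\lesssim(\tau\la\xi\ra)^{-\theta}\la x\ra^b\ ,\\
\la\xi\ra^{-\theta}\la\lambda\ra^{-1}&\lesssim\tau^\theta\la x\ra^{-\theta}\la\lambda\ra^{-1}+\la\xi\ra^{-\theta}\la x\ra^{-1}\ .
\end{align*}
The first two follow from \eqref{max}, because $b+\theta\le0$ and $\theta-1\le b$. For the third, either $8\tau\la\xi\ra\geq\la x\ra$ or $\la\lambda\ra\geq\frac34\la x\ra$. We multiply them by $\la\xi\ra^{s_+}$, apply them to $\pi_+\phi$, and use (a), \eqref{dec} and \eqref{rem}. This gives
\begin{gather}
\tau^\theta|\Pi(k\phi)|_{\sigma,b}\lesssim N(\phi)+N'(\phi)\ ,\qquad\tau^\theta|\Pi(k\phi)|_{0,-\theta}\lesssim N(\phi)\ ,\label{up}\\
\|\chi\,\ee^{itD^2}\pi_+\phi\|_{H^s}\lesssim\tau^\theta|\Pi(k\phi)|_{\sigma,-1}+N(\phi)\ .\label{low}
\end{gather}

\emph{Step 3: conclusion.} Let $K:=\|\ee^{itD^2}\pi_+u_0\|_{H^s_\ul}$, which is finite. Since $b<-1/2$, we have $N(u_0)\lesssim1$ and $N'(u_0)\lesssim K$. Also $\|Dk\|_Z\lesssim1$. So \eqref{feq}, \eqref{inv} and \eqref{up} give
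\begin{equation}\label{fb}
|f|_{\sigma,a}\lesssim\tau^\sigma(1+K)\ ,\qquad|f|_{0,\sigma}\lesssim\tau^\sigma\ .
\end{equation}
By \eqref{YH}, $\|\psi_{t,iy}\|_{H^{1+s}}\lesssim1+K$.

Conversely, $\la x\ra\lesssim\la\lambda\ra+\tau\la\xi\ra$, so that
$$|f|_{\sigma,0}\lesssim|f|_{0,\sigma}+\tau^\sigma\|f\|_{H^{1+s}}\lesssim\tau^\sigma\big(1+\|\psi_{t,iy}\|_{H^{1+s}}\big)\ .$$
We read \eqref{feq} as an expression for $\Pi(ku_0)$. By \eqref{pert} and $\theta<a$, for every $\e>0$,
$$\tau|\Pi(ku_0)|_{\sigma,-1}\lesssim\tau+|f|_{\sigma,\theta}\le\tau+\e|f|_{\sigma,a}+C_\e|f|_{\sigma,0}\ .$$
Dividing by $\tau^\sigma$ and using \eqref{low} and \eqref{fb}, we obtain
$$\|\chi\,\ee^{itD^2}\pi_+u_0\|_{H^s}\le C\e K+C_\e\big(1+\|\psi_{t,iy}\|_{H^{1+s}}\big)\ .$$
Both bounds apply to every translate of $u_0$, and translating $u_0$ amounts to changing $\Re z$. We take the supremum over translates and choose $\e$ small. In view of \eqref{split}, the lemma follows. \qed

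\section{Proof of the explicit formula in the general case}\label{s:main}
We need an approximation lemma and a stability lemma for \eqref{lin}. Both are proved at the end of the section.

\begin{lemma}\label{approx}
There are linear maps $J_\e:\X^s\to H^\infty_r$, independent of $s$, such that $\|J_\e u_0\|_{s,T}\le C_{s,T}\|u_0\|_{s,T}$, and $S(t)J_\e u_0\to S(t)u_0$ in $H^s_\loc$ as $\e\to0$, for every $t$.
\end{lemma}

\begin{lemma}\label{stab}
For real $u_0\in H^s_\ul$, equation \eqref{lin} has at most one solution in $H^{1/2}_+$. Suppose that $t_n\to t$, and that $u_0^n$ is real, bounded in $H^s_\ul$, and converges to $u_0$ in $\mathcal D'$. Suppose that the corresponding equations, with $z$ fixed, have solutions $\psi_n$ which are bounded in $H^{1+s}_+$. Then $\psi_n$ converges in $H^{1/2}$ to the solution $\psi$ of \eqref{lin}, and $\la L_{u_0^n}\psi_n\vert\psi_n\ra\to\la L_{u_0}\psi\vert\psi\ra$.
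\end{lemma}

\subsection{The flow and the formula}
Let $u$ be a regular solution with $\|u_0\|_{s,2T}\le M$. Theorem \ref{comp} bounds $u(t)$ in $H^s_\ul$ for $|t|\le2T$. Its converse part, applied to the solution $u(t+\cdot)$, then bounds the linear evolution of $u(t)$. Together with \eqref{Wb}, this gives, for $|t|\le T$,
\begin{equation}\label{bounds}
\|u(t)\|_{s,T}\le C(s,M,T)\ ,\qquad\|\psi_{t,z}\|_{H^{1+s}}\le C(s,M,T)\|k_z\|_{H^{1+s}}\ .
\end{equation}

Now let $u_0\in\X^s$, and let $u^\e$ be the regular solution with datum $J_\e u_0$. By \eqref{bounds} and Lemmas \ref{reg} and \ref{stab}, equation \eqref{lin} has a unique solution $\psi$, we have $\|\psi\|_{L^2}^2=\pi/\Im z$, and $u^\e(t,z)$ converges to the right hand side of \eqref{formula}. The family $u^\e(t)$ is bounded in $H^s_\ul$, and all its limit points in $\mathcal D'$ have the same Poisson extension. Hence it converges, and we call the limit $\Phi_tu_0$.

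The bounds \eqref{bounds} pass to the limit, so $\Phi_tu_0\in\X^s$ and (ii) holds. The same argument now applies to any boundedly convergent sequence in $\X^s$ and any $t_n\to t$, which proves the continuity in (i). Uniqueness of the extension and the group law follow by approximation.

\subsection{Strong continuity}
We prove (iii). By Lemma \ref{approx} and a diagonal argument, we may assume that $u_0^n\in H^\infty_r$. We may also assume $t\neq0$. Choose $y$ as in Lemma \ref{key}, take $z=iy$, and set
$$f_n:=\psi_n-k\ ,\qquad f:=\psi-k\ ,\qquad\phi_n:=u_0^n-u_0\ .$$
By \eqref{fb} and Fatou's lemma, $\|f\|_Y\lesssim\tau^\sigma$. Subtracting the equations \eqref{feq}, we get
$$(Q+iy)(f_n-f)+2t\,\Pi\big(u_0^n(f_n-f)\big)=-2t\,\Pi(k\phi_n)-2t\,\Pi(\phi_nf)\ .$$
Hence, by \eqref{YH}, \eqref{inv} and \eqref{up},
\begin{equation}\label{diff}
\|\psi_n-\psi\|_{H^{1+s}}\lesssim N(\phi_n)+N'(\phi_n)+\tau^\theta\|\Pi(\phi_nf)\|_Z\ .
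\end{equation}
The first two terms tend to $0$ by dominated convergence and \eqref{split}. The third tends to $0$ by Lemma \ref{prod}. Using Lemma \ref{prod} again, $g_n:=L_{u_0^n}\psi_n$ converges in $H^s_+$.

By \eqref{conj}, $\Pi(u^n(t)k)=Dk-W_n(t)g_n$. By \eqref{Wb}, the operators $W_n(t)$ are uniformly bounded on $H^s_+$ and on $H^{1+s}_+$. Approximating the limit of $g_n$ by elements of $H^{1+s}_+$, we see that $W_n(t)g_n$ is bounded in $H^s$ and precompact in $H^s_\loc$. By \eqref{rec}, $u^n(t)$ is precompact in $H^s_\loc$, and (iii) follows.

\subsection{The equation and uniqueness}
If $s\geq0$, then (iii) and Lemma \ref{approx} show that $u^\e(t)\to\Phi_tu_0$ in $L^2_\loc$ for each $t$. The bounds in $L^2_\ul$ are locally uniform in $t$, so we can pass to the limit in the weak form of \eqref{BO}. If $s>3/2$, then $H^s_\ul\subset W^{1,\infty}$.

It remains to compare two solutions $u_1,u_2\in L^\infty(I,W^{1,\infty})$ with the same datum, on a bounded interval $I\ni0$. Let $w:=u_1-u_2$, $c:=u_1+u_2$ and $\rho(x):=(1-i\e x)^{-1}$. We have $\partial_x|D|=\mathcal H\partial_x^2$, where $\mathcal H$ is the Hilbert transform. Since $\rho(x)-\rho(x')=i\e(x-x')\rho(x)\rho(x')$,
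$$\mathcal E:=[\partial_x|D|,\rho]w=\mathcal H(2\rho'w_x+\rho''w)-\frac{i\e}\pi\,\rho\int\rho''w\,dx\ .$$
This holds for $w\in\mathcal S$, and for $w\in W^{1,\infty}$ by approximation. Thus $\|\mathcal E\|_{L^2}\lesssim\e^{1/2}\|w\|_{W^{1,\infty}}$ for $\e\le1$. The function $h:=\rho w\in L^\infty(I,H^1)$ solves
$$\partial_th=\partial_x|D|h-\partial_x(ch)+c\rho'w-\mathcal E\ ,\qquad h(0)=0\ ,$$
and $|\rho'|\le\e|\rho|$. So $\frac d{dt}\|h\|_{L^2}^2$ is bounded in modulus by $C(\|h\|_{L^2}^2+\e)$, and Gronwall's lemma gives $\|\rho w(t)\|_{L^2}^2\lesssim\e$. Letting $\e\to0$, we obtain $w=0$.

\subsection{Proof of the two lemmas}
We start with Lemma \ref{approx}. Let $\varphi\in\mathcal S$ be real and even, with $\varphi(0)=1$ and $\hat\varphi$ supported in $[-1,1]$. For $0<\e\le1/2$, set $J_\e:=\varphi(\e D)\varphi(\e x)$. By Fourier inversion, the operator
$$J_{\e,t}:=\ee^{itD^2}J_\e\ee^{-itD^2}=\varphi(\e D)\,\varphi(\e(x+2tD))$$
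is an average of translations and modulations of size $O(\e)$. So it is bounded on $H^s_\ul$, uniformly in $\e$ and $|t|\le T$, and $J_{\e,t}g\to g$ in $H^s_\loc$ for every $g\in H^s_\ul$. Since $J_\e$ moves frequencies by at most $1/2$,
$$\ee^{itD^2}\pi_+J_\e u_0=\pi_+J_{\e,t}\,\ee^{itD^2}(\pi_++\pi_0)u_0\ .$$
The lemma now follows from \eqref{split}.

We turn to Lemma \ref{stab}. Let $g\in H^{1/2}_+$ satisfy $(x-\overline z)g=2tL_{u_0}g$. We pair this equation with $\chi(x/R)g$, which tends to $g$ in $H^{1/2}$ as $R\to\infty$, and take imaginary parts. In the limit,
$$\Im z\,\|g\|_{L^2}^2=2t\Im\la L_{u_0}g\vert g\ra=0\ .$$
This proves uniqueness.

Next, $(x-\overline z)(\psi_n-k_z)=2t_nL_{u_0^n}\psi_n$ is bounded in $H^{-1/2}$, and $\psi_n$ is bounded in $H^{1+s}$ with $1+s>1/2$. By Rellich's theorem, $\psi_n$ is precompact in $H^{1/2}$. Let $\psi$ be the limit of a subsequence. For $-1/2<s'<\min(s,0)$, we have $u_0^n\to u_0$ in $H^{s'}_\loc$. So Lemma \ref{prod}(ii) gives $L_{u_0^n}\psi_n\to L_{u_0}\psi$ in $H^{-1/2}$ along this subsequence. Hence $\psi$ solves \eqref{lin}, and uniqueness shows that the whole sequence converges. This finishes the proof of Theorem \ref{main}. \qed

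\section{Proof of the divergence theorem}\label{s:div}
We use the notation of Section \ref{s:comp} with $s=0$. The time $t\neq0$ is fixed. After a translation, $z=iy$, where now $y>0$ is arbitrary. We do not need Step 1, and \eqref{dec} and \eqref{rem} hold for any $y>0$.

Suppose that $u^n(t,z)$ is bounded below along a subsequence. By \eqref{formula} and \eqref{form}, and since $\|\psi_n\|_{L^2}^2=\pi/y$, the sequence $f_n:=\psi_n-k$ is bounded in $H^{1/2}$. By \eqref{feq} and Lemma \ref{prod},
$$|f_n|_{0,1}\lesssim1+\|u_0^nf_n\|_{L^2}\lesssim1+|f_n|_{0,3/4}\ .$$
The left hand side is finite by Lemma \ref{reg}, so it is bounded, by interpolation with $L^2$. Therefore
$$|f_n|_{1/2,0}\lesssim|f_n|_{0,1/2}+\|f_n\|_{H^{1/2}}\lesssim1\ .$$
Lemma \ref{prod} then bounds $|\Pi(u_0^nf_n)|_{1/2,-3/4}$, and \eqref{feq} bounds $|\Pi(ku_0^n)|_{1/2,-1}$. By \eqref{dec} and \eqref{rem}, $|\pi_+u_0^n|_{-1/2,-1}\lesssim1$. Since $\la x\ra\lesssim\la\lambda\ra\la\xi\ra$, property (a) shows that $\la x\ra^{-3/2}\ee^{itD^2}\pi_+u_0^n$ is bounded in $H^{-1/2}$. By \eqref{split}, $S(t)u_0^n$ is bounded in $H^{-1/2}_\loc$. Its limit $S(t)u_0$ then belongs to this space, a contradiction.

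For the example, let $c(x):=(\log(2+x^2))^{-1/2}$, which is a symbol of order $0$. The kernel of $\ee^{iD^2}$ is a multiple of $\ee^{-i(x-x')^2/4}$. Hence, for some $\alpha\neq0$,
$$\ee^{iD^2}u_0=\alpha\,\ee^{-ix^2/4}\Big(\hat c(-x/2)+\int\ee^{ixx'/2-ix'^2/2}c(x')\,dx'\Big)\ .$$
The oscillatory integral is a smooth function of $x$. The distribution $\hat c(-x/2)$ is smooth and rapidly decreasing away from $0$. Its Fourier transform is a multiple of $c(2\xi)$, and $\int_1^\infty c(2\xi)^2\,d\xi/\xi=\infty$. So $\ee^{iD^2}u_0$ is not microlocally in $H^{-1/2}$ at $x=0$, $\xi>0$. By \eqref{split}, $S(1)u_0\notin H^{-1/2}_\loc$. \qed

\section{Proof of the results on almost periodic data}\label{s:ap}
We begin with part (i) of Theorem \ref{ap}. By Bochner's criterion and the module containment theorem \cite[Chapters 1 and 4]{F}, it suffices to show that $u(t,\cdot+x_n)$ converges uniformly whenever $u_0(\cdot+x_n)$ does. If it does not, there are $n_j,n_j'\to\infty$ and points $p_j$ such that
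$$|u(t,p_j+x_{n_j})-u(t,p_j+x_{n'_j})|\geq\eta>0\ .$$
Along a subsequence, $u_0(\cdot+p_j+x_{n_j})$ and $u_0(\cdot+p_j+x_{n'_j})$ converge boundedly in $\X^s$ to the same limit. The flow commutes with translations, and bounded convergence implies locally uniform convergence because $s>1/2$. This contradicts Theorem \ref{main}(i).

For part (ii) we must also control the derivatives transverse to $\omega$. They are handled by the following Lipschitz estimate.

\begin{lemma}\label{lip}
Let $s>3/2$ and $r:=s-1$. If $u_0,\tilde u_0\in\X^s$ and $\|u_0\|_{s,T},\|\tilde u_0\|_{s,T}\le M$, then, for $|t|\le T$,
$$\|\Phi_tu_0-\Phi_t\tilde u_0\|_{H^r_\ul}\le C(s,M,T)\,\|u_0-\tilde u_0\|_{r,T}\ .$$
\end{lemma}

We assume this lemma for the moment. With $D_\omega:=-i\omega\cdot\nabla$, the equation for $F$ is
$$\partial_tF=\omega\cdot\nabla(|D_\omega|F-F^2)\ .$$
By the energy method (see \cite{AA}), it has a unique maximal solution $F\in C(I,H^m(\T^d))$, and the local existence time depends only on the $H^m$ norm. The Kato--Ponce commutator estimate \cite{KP} gives
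$$\|F(t)\|_{H^m}\le\|F_0\|_{H^m}\exp\Big(C\Big|\int_0^t\|\nabla F(t')\|_{L^\infty}\,dt'\Big|\Big)\ .$$
So it suffices to bound $\nabla F$ in $L^\infty$ on $I\cap[-T,T]$ for every $T$.

For a function $g$ on $\T^d$ and $\vartheta\in\T^d$, set $g^\vartheta(x):=g(\vartheta+\omega x)$. We have $S(t)g^\vartheta=(\ee^{itD_\omega|D_\omega|}g)^\vartheta$, and this multiplier is unitary on every Sobolev space of $\T^d$. The trace theorem therefore gives
$$\|g^\vartheta\|_{r,T}\lesssim\|g\|_{H^{r+(d-1)/2}(\T^d)}\ ,\qquad r>0\ ,$$
uniformly in $\vartheta$. Let $s:=m-(d-1)/2>3/2$. The data $F_0^\vartheta$ are bounded in $\X^s$, and
$$\|F_0^\vartheta-F_0^{\vartheta'}\|_{s-1,T}\lesssim\|F_0(\cdot+\vartheta-\vartheta')-F_0\|_{H^{m-1}}\lesssim|\vartheta-\vartheta'|\ .$$
Each $F(t)^\vartheta$ is a Lipschitz solution of \eqref{BO}, so it equals $\Phi_tF_0^\vartheta$ by the uniqueness proved in Section \ref{s:main}. Since $H^{s-1}_\ul\subset L^\infty$, Lemma \ref{lip} yields
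$$|F(t,\vartheta)-F(t,\vartheta')|\le C_T|\vartheta-\vartheta'|\ ,\qquad t\in I\cap[-T,T]\ .$$
Hence $I=\R$. \qed

\medskip
We finally prove Lemma \ref{lip}. By Lemma \ref{approx}, we may assume that both solutions are regular. We mark with a tilde the objects attached to $\tilde u$. Apply \eqref{diff} and \eqref{pert} with $r$ in place of $s$, so that $\theta=0$ and $\|f\|_Y\lesssim\tau$. For a suitable $y$ and all $z$ with $\Im z=y$, we get $\|\psi-\tilde\psi\|_{H^{r+1}}\lesssim\|u_0-\tilde u_0\|_{r,T}$. Therefore
\begin{equation}\label{l1}
\|L_{u_0}\psi-L_{\tilde u_0}\tilde\psi\|_{H^r}\lesssim\|u_0-\tilde u_0\|_{r,T}\ .
\end{equation}

Next, $W'=P_uW$ on $H^\infty_+$, where
$$P_u:=B_u+iL_u^2=iD^2-2T_u\partial_x-2T_{\partial_x\overline{\Pi u}}$$
is the form of the Lax pair used in \cite{KLV}. With $\phi:=u-\tilde u$, we claim that
\begin{equation}\label{l2}
\|(P_u-P_{\tilde u})h\|_{H^r}\lesssim\|\phi\|_{H^r_\ul}\|h\|_{H^{r+1}}\ .
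\end{equation}
For the term $T_\phi\partial_xh$, this holds because $H^r$ is an algebra. For the other term, write $h=\sum_{j\geq0}h_j$, with $\hat h_j$ supported in $[2^j-1,2^{j+1}-1]$. Only the frequencies of $\overline{\Pi\phi}$ in $[-2^{j+1},0]$ contribute to $\Pi(h_j\partial_x\overline{\Pi\phi})$, and the result has frequencies in $[0,2^{j+1}]$. Choose $0<\nu<\min(1,r-1/2)$, so that $H^r_\ul$ embeds in the H\"older space $C^\nu$. A smooth truncation of $\partial_x\overline{\Pi\phi}$ to frequencies $\lesssim2^j$ is $O(2^{j(1-\nu)}\|\phi\|_{C^\nu})$ in $L^\infty$. Thus
$$\|\Pi(h_j\partial_x\overline{\Pi\phi})\|_{H^r}\lesssim2^{-j\nu}\|\phi\|_{H^r_\ul}\|h\|_{H^{r+1}}\ ,$$
and summation over $j$ gives \eqref{l2}.

By Theorem \ref{comp}, \eqref{Wb}, \eqref{l2} and Duhamel's formula
$$W(t)-\tilde W(t)=\int_0^tW(t)W(t')^*\big(P_{u(t')}-P_{\tilde u(t')}\big)\tilde W(t')\,dt'\ ,$$
the norm of $W(t)-\tilde W(t)$ from $H^s_+$ to $H^r_+$ is at most $C|\int_0^t\|\phi(t')\|_{H^r_\ul}dt'|$. On the other hand, \eqref{conj} gives
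$$\Pi(\phi(t)k_z)=(\tilde W(t)-W(t))L_{\tilde u_0}\tilde\psi+W(t)\big(L_{\tilde u_0}\tilde\psi-L_{u_0}\psi\big)\ ,$$
and $L_{\tilde u_0}\tilde\psi$ is bounded in $H^s$, by \eqref{Wb}. Using \eqref{rec2} and \eqref{l1}, we arrive at
$$\|\phi(t)\|_{H^r_\ul}\lesssim\|u_0-\tilde u_0\|_{r,T}+\Big|\int_0^t\|\phi(t')\|_{H^r_\ul}\,dt'\Big|\ .$$
Gronwall's lemma completes the proof. \qed

\section{Final remarks}\label{s:final}
For $s<0$, we call $\Phi_tu_0$ a solution in the sense of the continuous extension of the flow, as in \cite{GKT,KLV}. Uniqueness among all distributional solutions is proved here only in the Lipschitz class.

Theorems \ref{comp} and \ref{div} leave open the borderline case where the linear solution lies in $H^{-1/2}_\loc$ and is no smoother. We have not considered data which grow at infinity.

Our bounds depend on the time interval. We do not know whether smooth quasiperiodic solutions remain bounded as $t\to\infty$, or whether they are almost periodic in time, as periodic solutions are \cite{GKT}. Formula \eqref{formula} turns these questions into questions about the linear equation \eqref{lin}.

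\end{document}
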